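\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\title{The Sharp Constant for Differentially Private\\ Orthogonal Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The usual way to privately release all anchored range counts on a grid of side $n$ in dimension $d$ is to factor the query matrix and add Gaussian noise. It has not been known whether this gives the best leading constant in the maximum error. We show that it does not, and we find the best constant for every $d\ge2$. Under $\rho$-zero-concentrated differential privacy, the least expected $\ell_\infty$ error of any mechanism is $(J_d^{3/2}+o(1))\pi^{-d}\rho^{-1/2}\log^{d+1/2}n$, where $J_d$ is an explicit integral of the density of a sum of $d$ uniform variables. The best Gaussian noise has $\sqrt d$ in place of $J_d^{3/2}$. This is strictly larger, by a factor that tends to $\sqrt2$ as $d$ grows. One multiscale Gaussian field drives both bounds: its exponential serves as a test function in the lower bound and as a penalty in the optimal mechanism.
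\end{abstract}

\section{Introduction}

Orthogonal range counting is one of the basic tasks of private data analysis. A database is a finite multiset of points of the grid $\X=\{0,\dots,n-1\}^d$, written as a histogram $D\in\mathbb Z_{\ge0}^{\X}$. We must release the number of points in every anchored box, $(AD)(t)=\sum_{x\le t}D(x)$, where $\le$ is coordinatewise. This is the unnormalized distribution function of the data, and the count of any other box is a signed sum of $2^d$ of its values. We measure a mechanism $M$ by its maximum error,
\[
\err(M)=\sup_D\ \E\|M(D)-AD\|_\infty ,
\]
and we work with $\rho$-zero-concentrated differential privacy ($\rho$-zCDP) \cite{BS16}.

Polylogarithmic error was first achieved by tree mechanisms \cite{DNPR10,CSS11}, which are instances of the matrix mechanism \cite{LMH15}. With Gaussian noise, the matrix mechanism is governed by the factorization norm $\gamma_2$. This norm is $\frac1\pi\log n+O(1)$ for $d=1$ \cite{Mat93}, and it is multiplicative under tensor products. A union bound over the $n^d$ queries therefore gives
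\begin{equation}\label{eq:gauss}
\err(M)\le\bigl(\sqrt d+o(1)\bigr)\frac{\log^{d+1/2}n}{\pi^d\sqrt\rho}.
\end{equation}
The constants in such bounds matter in applications, and much work has gone into them \cite{FHU23,HUU23}.

Lower bounds for arbitrary mechanisms have been less precise. Discrepancy and factorization arguments give $\Omega(\log^dn)$ \cite{MN12,MNT20}. For $d=1$, the order $\log^{3/2}n$ was recently shown to be necessary \cite{BDL26,HL26}. In higher dimensions the analogous factor $\sqrt{\log n}$ has now been obtained for Tusn\'ady's problem \cite{Wei26,Wen26,Lei26}, for online thinning \cite{Lei26}, and for small deviations of the Brownian sheet \cite{BNU26}. All these arguments lose constant factors. They do not decide whether \eqref{eq:gauss} can be improved.

There is some reason to expect an improvement. For unrelated counting queries, non-Gaussian noise avoids the cost of the union bound \cite{SU16,DK22}. Range counts are strongly correlated, however, and the recent lower bounds show that only a constant factor can be at stake.

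\subsection{Our contributions}

We determine that factor in every dimension $d\ge2$. Let $g$ be the density of the sum of $d$ independent uniform variables on $[0,1]$. Let $s_*$ be the unique solution in $(0,d)$ of
\begin{equation}\label{eq:sstar}
\int_{s_*}^d g(s)\,ds=(d-s_*)\,g(s_*),\qquad\text{and put}\qquad J_d=\int_0^d g(\min\{s,s_*\})^{2/3}\,ds .
\end{equation}

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $\rho>0$, and let $n\to\infty$.
\begin{enumerate}
\item[(a)] The infimum over all $\rho$-zCDP mechanisms is
\[
\inf_M\ \err(M)=\bigl(J_d^{3/2}+o(1)\bigr)\frac{\log^{d+1/2}n}{\pi^d\sqrt\rho}.
\]
\item[(b)] Over $\rho$-zCDP mechanisms $M(D)=AD+Z$ with $Z$ a Gaussian vector whose law does not depend on $D$, the same formula holds with $\sqrt d$ in place of $J_d^{3/2}$. Moreover $J_d^{3/2}<\sqrt d$.
\end{enumerate}
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{lccc}
\toprule
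Dimension & All mechanisms, $J_d^{3/2}$ & Gaussian noise, $\sqrt d$ & Ratio\\
\midrule
$d=2$ & $(2-\sqrt2)\bigl(\frac{6+2\sqrt2}{5}\bigr)^{3/2}\approx1.374$ & $1.414$ & $0.972$\\
$d=3$ & $1.631$ & $1.732$ & $0.942$\\
$d\to\infty$ & $\sim\sqrt{d/2}$ & $\sqrt d$ & $\to1/\sqrt2$\\
\bottomrule
\end{tabular}
\caption{Optimal errors in units of $\pi^{-d}\rho^{-1/2}\log^{d+1/2}n$. The lower bound in the first column is proved in Section~\ref{sec:lower} and the matching mechanism is in Appendix~\ref{app:upper}. The second column is proved in Appendix~\ref{app:gauss}.}
\end{table}

The lower bound allows biased and data-dependent noise. It uses only that the Kullback--Leibler divergence between neighboring outputs is at most $\rho$. The upper bound controls R\'enyi divergences of all orders. Hence the same constant is optimal for every privacy notion between these two.

The database size is unrestricted throughout, and we make no claim about running time. The constant for $d=1$ is not determined here, since the error terms in both of our proofs vanish only for $d\ge2$.

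\paragraph{Related techniques.}
The closest argument is Wengiel's lower bound for Tusn\'ady's problem \cite{Wen26}. It evaluates a product test function with nearly linear response at the Rosenblatt coordinates of a conditioned Gaussian vector. We use that idea, on all frequency levels at once and with a test function that loses no constant. Our test function is a truncated Gaussian multiplicative chaos, analyzed by the second moment method as in \cite{Ber17}. The constraints it must satisfy resemble those of the nonhierarchical random energy model \cite{BK06}. Scoring each possible location of the changed point, and evaluating the score at a uniformly random location, is a device of Harrison and Leeman \cite{HL26}. The reduction to data-independent noise follows \cite{BDKT12}. Establishing privacy on a typical set and then extending it is a familiar strategy \cite{BCSZ18}.

\section{Preliminaries}

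Logarithms are natural. For a nonnegative vector $u$ we write $|u|=\sum_iu_i$, and for a real number $a$ we write $a_\pm=\max\{\pm a,0\}$. The optimal errors are nondecreasing in $n$, so we may assume that $n=2^{m+1}-1$. Put
\[
L=\log n,\qquad R=\pi^{-d}L^{d+1/2}.
\]
We fix a small parameter $0<\kappa<\min\{s_*,1/4\}$, which tends to $0$ at the end of each proof. Constants $C,c>0$ may depend on $d,\rho,\kappa$, while $C_d$ depends only on $d$. All $o(1)$ terms refer to $m\to\infty$.

\paragraph{Privacy.}
Two databases are neighbors if one is obtained from the other by adding a point.

\begin{definition}[\cite{BS16}]
A mechanism is $\rho$-zCDP if $D_\alpha(M(D)\|M(D'))\le\alpha\rho$ for all neighbors $D,D'$ and all $\alpha>1$, where $D_\alpha$ is the R\'enyi divergence. We call it $\rho$-KL-private if $\KL(M(D)\|M(D'))\le\rho$ for all neighbors.
\end{definition}

The first notion implies the second. Both survive post-processing, and in both the parameters of independent mechanisms add. Recall that $\gamma_2(B)$ is the minimum, over factorizations $B=B_1B_2$, of the largest row norm of $B_1$ times the largest column norm of $B_2$. Adding Gaussian noise to $B_2D$ answers $n^d$ linear queries $B$ under $\rho$-zCDP with error at most $\gamma_2(B)\sqrt{\log(2n^d)/\rho}$.

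\paragraph{Standard inequalities.}
We use the following facts in finite dimension.
\begin{itemize}
\item \emph{Donsker--Varadhan:} $\E_{P'}S\le\KL(P'\|P)+\log\E_Pe^S$.
\item \emph{Gaussian integration by parts:} if $\xi$ is standard normal, $f$ is increasing and $C^1$, and $\E|\xi f(\xi)|<\infty$, then $\E\,\xi f(\xi)=\E f'(\xi)$.
\item \emph{Gaussian correlation} \cite{Roy14}: a centered Gaussian measure $\mathcal G$ satisfies $\mathcal G(S\cap S')\ge\mathcal G(S)\mathcal G(S')$ for closed symmetric convex sets $S,S'$. Let $f,f'$ be even convex functions. Integrating over sublevel sets gives $\E e^{-f-f'}\ge\E e^{-f}\,\E e^{-f'}$. It also shows that reweighting $\mathcal G$ by $e^{-f}$ cannot decrease the probability of $\{f'\le s\}$.
\item \emph{Pr\'ekopa} \cite{Pre73}: if $\mathcal P$ has a log-concave density and $\Phi$ is convex, then $s\mapsto\mathcal P(\Phi\le s)$ is log-concave.
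\end{itemize}

\paragraph{The density $g$.}
The function $g$ is continuous, at most $1$, symmetric about $d/2$, and strictly increasing on $[0,d/2]$ from $g(0)=0$. Let $F(\tau)=\int_0^\tau g$. The function $\tau g(\tau)-F(\tau)$ starts at $0$, increases strictly up to $d/2$, and then decreases strictly to $-1$. Its unique positive zero lies in $(d/2,d)$ and maximizes $F(\tau)/\tau$. By symmetry, that zero is $d-s_*$. Thus $s_*<d/2$ is well defined, and
\begin{equation}\label{eq:F}
F(\tau)\le g(s_*)\,\tau\qquad(0\le\tau\le d).
\end{equation}
Define the continuous, positive, nondecreasing function
\[
p(s)=g\bigl(\min\{\max\{s,\kappa\},s_*\}\bigr),\qquad\text{and let}\qquad J^{(\kappa)}=\int_0^dp^{2/3}.
\]
Since $g\le p$ on $[0,s_*]$, equation \eqref{eq:sstar} gives
\begin{equation}\label{eq:J}
\int_0^dp^{-1/3}g\le J^{(\kappa)},\qquad\text{and both sides tend to $J_d$ as $\kappa\to0$.}
\end{equation}

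\begin{lemma}[Box constraints]\label{lem:box}
For $b\in[0,1]^d$ and $0\le\sigma\le|b|$,
\[
\int_{0\le u\le b,\ |u|\ge\sigma}\frac{du}{p(|u|)}\le|b|-\sigma .
\]
\end{lemma}
\begin{proof}
Since $g\le p$ on $[0,s_*]$, the part with $|u|\le s_*$ contributes at most the length of $[\sigma,|b|]\cap[0,s_*]$. Let $\sigma'=\max\{\sigma,s_*\}$ and suppose $\sigma'\le|b|$. The map $u\mapsto b-u$ shows that the part with $|u|\ge\sigma'$ has volume at most $F(|b|-\sigma')$. There $p=g(s_*)$, so by \eqref{eq:F} this part contributes at most $|b|-\sigma'$.
\end{proof}

\paragraph{Periodic queries.}
Identify $\X$ with $\mathbb Z_n^d$. Let $\psi(t)=\frac{n-1}{2n}-\frac tn$ for $0\le t<n$, extended periodically, and put
\[
v_x(t)=\prod_{i=1}^d\psi(t_i-x_i),\qquad \Psi D=\sum_xD(x)v_x .
\]
We use the inner product $\ip f{f'}=\avg_tf(t)f'(t)$, its norm $\|\cdot\|_2$, and the Fourier coefficients $\hat f(k)=\avg_tf(t)e^{-2\pi\mathrm ik\cdot t/n}$ with $|k_i|<2^m$. The function $\psi$ has mean zero and $\psi(t)-\psi(t-1)=\mathbf 1[t=0]-1/n$. Hence
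\begin{equation}\label{eq:psi}
\psi(t)=\sum_{k=1}^{2^m-1}\frac{\sin(2\pi k(t+\frac12)/n)}{n\sin(\pi k/n)},\qquad
w_k:=|\hat v_x(k)|=\prod_i\frac{\mathbf 1[k_i\ne0]}{2n|\sin(\pi k_i/n)|}.
\end{equation}
Here $w_k=0$ if some $k_i=0$. We call $k$ \emph{active} if $w_k>0$.

\begin{lemma}\label{lem:periodic}
A mechanism for $A$ yields one for $\Psi$, and conversely, with $o(R)$ more error and $o(1)$ more privacy loss in either notion. The conversion adds an independent Gaussian estimate of $\pm(A-\Psi)D$.
\end{lemma}
\begin{proof}
In one dimension, $\mathbf 1[x\le t]=\psi(t-x)+\bigl(\frac{t-x}n+\frac{n+1}{2n}\bigr)$. The first matrix has $\gamma_2$ norm at most $\sum_k|\hat\psi(k)|\le Cm$, and the second has $\gamma_2$ norm at most $2$. Expanding the tensor power gives $\gamma_2(A-\Psi)\le Cm^{d-1}$. So $A-\Psi$ can be answered under $m^{-1}$-zCDP with error $O(m^d)$.
\end{proof}

\paragraph{Frequency blocks.}
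For $r\in\{0,\dots,m-1\}^d$, the \emph{block} $B_r$ consists of all $k$ with $\lfloor\log_2\max\{1,|k_i|\}\rfloor=r_i$ for each $i$. Its \emph{level} is $|r|$. Levels range over $0\le\ell<dm$, the last few being empty. Let $P_\ell$ and $P_{\ge\ell}$ be the orthogonal projections onto level $\ell$ and onto all levels at least $\ell$.

In one dimension the sum of $w_k$ over block $r$ is $\frac{\log2}\pi+O(2^{-r}+4^{r-m})$. Therefore, for bounded Riemann integrable $f$,
\begin{equation}\label{eq:riemann}
\sum_rf(r/m)\sum_{k\in B_r}w_k=(L/\pi)^d\Bigl(\int_{[0,1]^d}f+o(1)\Bigr).
\end{equation}

For $t\in\mathbb Z_n$ at cyclic distance $\|t\|>0$ from $0$, let $j(t)=\lfloor\log_2(n/\|t\|)\rfloor$, and let $j(0)=m$. Then $1\le j(t)\le m$, and each value $j$ is taken by at most a $3\cdot2^{-j}$ fraction of the points. For $t\in\X$ define $j(t)$ coordinatewise. The \emph{depth} of $t$ at level $\ell$ is $\Delta_\ell(t)=|j(t)|-\ell$. It follows that
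\begin{equation}\label{eq:fraction}
\avg_t\mathbf 1[\Delta_\ell(t)=\Delta]\le C_d\,m^{d-1}2^{-\ell-\Delta}.
\end{equation}

A random field $f$ on $\X$ is \emph{stationary} if $\E f(t)f(t')=H(t'-t)$ for some function $H$. Its \emph{spectrum} is $\E|\hat f(k)|^2=\hat H(k)\ge0$.

\begin{lemma}[Fourier estimates]\label{lem:fourier}
\leavevmode
\begin{enumerate}
\item[(i)] Suppose a stationary field has spectrum $a_rw_k$ on $B_r$, with $0\le a_r\le a$. Let $K_r$ be the covariance function of its component in $B_r$. With $j=j(t)$ and $\Delta=\Delta_\ell(t)$,
\[
|K_r(t)|\le C_d\,a\,2^{-\sum_i(r_i-j_i)_+},\qquad \sum_{|r|\ge\ell}|K_r(t)|\le C_d\,a\,(1+|\Delta|)^d\,2^{-\Delta_-}.
\]
\item[(ii)] If $f$ is stationary and $|H(t)|\le h(\Delta_\ell(t))$ for all $t$, then
\[
\E\|P_\ell f\|_2^2\le C_d\,m^{d-1}\sum_{\Delta\in\mathbb Z}(1+|\Delta|)^d\,2^{-|\Delta|}\,h(\Delta).
\]
\end{enumerate}
\end{lemma}
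\begin{proof}
We first show that for $z\in\{2,4\}$,
\begin{equation}\label{eq:count}
\sum_{|r|\ge\ell}z^{-\sum_i(r_i-j_i)_+}\le C_d(1+|\Delta|)^dz^{-\Delta_-}.
\end{equation}
Suppose the positive part of $r-j$ has coordinate sum $q$. Then the negative part has sum at most $q+\Delta$, so $q\ge\Delta_-$. There are at most $(1+q)^{d-1}(1+q+\Delta)^d$ such $r$, and summing over $q$ gives \eqref{eq:count}.

For (i), $K_r$ is $a_r$ times a product of one-dimensional sums. Each of these is $O(1)$. By Abel summation and the monotonicity of $w_k$, it is also $O(2^{j_i-r_i})$. This gives the first bound, and \eqref{eq:count} gives the second.

For (ii), let $F_r$ be the product of the Fej\'er kernels of orders $2^{r_i+2}$. Its Fourier coefficients on $\mathbb Z_n^d$ are nonnegative, and they are at least $2^{-d}$ on $B_r$. Since $\hat H\ge0$,
\[
\E\|P_\ell f\|_2^2\le2^d\avg_tH(t)\sum_{|r|=\ell}F_r(t).
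\]
Also $0\le F_r(t)\le C_d2^{|r|}4^{-\sum_i(r_i-j_i)_+}$. Apply \eqref{eq:count} and \eqref{eq:fraction}, noting that $2^{-\Delta}4^{-\Delta_-}=2^{-|\Delta|}$.
\end{proof}

\section{Our lower bound}\label{sec:lower}

\subsection{Proof overview}

We first replace the mechanism by additive noise $Z$ with a smooth density. We then map $Z$ to a standard Gaussian vector $U$, one Fourier coordinate at a time, going from high frequencies to low. From $U$ we build a stationary Gaussian field $Y$ on $\X$. Its variance is spread over the frequency levels according to a \emph{profile} $\beta$ of our choice.

The proof compares two estimates for the correlation $\E\ip ZY$.
\begin{itemize}
\item \textbf{Privacy bound (Lemma~\ref{lem:privacy}).} Suppose the coordinates of $U$ reacted strongly to the shifts $v_x$. Then a score built from $U$ would detect an added point. So they react weakly, which means that $Z$ moves a long way when $U$ does. This makes $\E\ip ZY$ large.
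\item \textbf{Accuracy bound (Lemma~\ref{lem:accuracy}).} A truncated and normalized version of $\sinh Y$ has $L^1$ norm at most about $1$. Its correlation with $Z$ is nearly that of $Y$. Hence $\E\ip ZY$ is at most about $\E\|Z\|_\infty$.
\end{itemize}

The second estimate limits the profile. Two points at depth $\Delta$ are correlated through certain frequencies of level at least $\ell$. Those frequencies may carry variance at most $2\Delta\log2$, because such pairs are rarer by a factor $2^{-\Delta}$ than pairs at depth $0$. Lemma~\ref{lem:box} says that the profile $1/p$ meets this limit at every level. For Gaussian noise only the limit at $\ell=0$ is needed, which explains the larger constant in Theorem~\ref{thm:main}(b).

\subsection{Setup and definitions}\label{sec:setup}

\begin{lemma}[Additive noise]\label{lem:additive}
Let $M$ be $\rho$-KL-private with $\err(M)\le\sqrt{d/\rho}\,R$. Then there is a random $Z_0\in\R^{\X}$ with
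\[
\E\|Z_0\|_\infty\le\err(M)+o(R),\qquad\E\|Z_0\|_\infty^2\le CR^2,\qquad\max_x\KL(Z_0+v_x\|Z_0)\le e^\kappa\rho+o(1).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:periodic} we may assume that $M$ answers $\Psi$, with parameter $\rho_1=\rho+o(1)$. Let $D$ be uniform on $\{0,\dots,q-1\}^{\X}$, and let $D^x$ be $D$ with the point $x$ added. The laws of $M(D)-\Psi D$ are tight as $q\to\infty$, so they converge to some $P$ along a subsequence. The laws of $M(D^x)-\Psi D^x$ are within total variation distance $1/q$ of them and have the same limit. By joint convexity,
\[
\KL\bigl(M(D^x)-\Psi D\,\|\,M(D)-\Psi D\bigr)\le\rho_1 .
\]
By lower semicontinuity, $\KL(P_x\|P)\le\rho_1$, where $P_x$ is $P$ shifted by $v_x$. Also $\E_P\|z\|_\infty\le\err(M)+o(R)\le R':=2\sqrt{d/\rho}\,R$.

Let $Z_0$ have law proportional to $\omega P$, where $\omega(z)=\exp(-\kappa\|z\|_\infty/R')$. Jensen's inequality gives $\E_P\omega\ge e^{-\kappa}$. The second moment bound follows because $\|z\|_\infty^2\omega(z)\le CR^2$. The first moment does not increase, because $\omega$ is decreasing in $\|z\|_\infty$.

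Write $f=dP_x/dP$ and $\omega_x(z)=\omega(z-v_x)$. Since $\|v_x\|_\infty\le1$, both $|\omega_x-\omega|$ and $|\log(\omega_x/\omega)|$ are at most $1/R'$. Since $f\log f-f+1\ge0$ and $\E_P\omega_xf=\E_P\omega$,
\[
\E_P\,\omega_xf\log f\le\E_P(f\log f-f+1)+\E_P\,\omega_x(f-1)\le\rho_1+1/R'.
\]
Hence $\KL(Z_0+v_x\|Z_0)\le e^\kappa(\rho_1+1/R')+1/R'$.
\end{proof}

We now define the objects used in the rest of the section.

\begin{itemize}
\item \textbf{Coordinates.} Let $(\phi_a)$ be the real orthonormal Fourier basis of $\R^{\X}$. It consists of the constant function and one cosine and one sine for each pair $\pm k$. An index $a$ inherits its block, level and weight $w_a$ from its frequency. We order the indices so that levels are nonincreasing, and we write $z_a=\ip z{\phi_a}$.

\item \textbf{Smoothed noise.} Let $Z=Z_0+\Gamma$, where $\Gamma=\sum_a\sqrt{\sigma_a}\,\xi_a\phi_a$ and the $\xi_a$ are standard normal variables independent of each other and of $Z_0$. We take $\sigma_a=\kappa^2m^dw_a$ for active $a$, and $\sigma_a=n^{-2d}$ otherwise. By \eqref{eq:riemann} and a union bound, $\E\|\Gamma\|_\infty\le C_d\kappa R$ for large $m$, and $\E\|\Gamma\|_\infty^2\le CR^2$. Adding $\Gamma$ does not increase the divergences in Lemma~\ref{lem:additive}.

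\item \textbf{Gaussian coordinates.} The vector $Z$ has a smooth positive density. Apply the conditional distribution function of $Z_a$ given $Z_{<a}$, and then the standard normal quantile function \cite{Ros52}. This defines a function $U_a(z)$ of $z_{\le a}$ with $\partial_aU_a>0$. The variables $U_a=U_a(Z)$ are independent standard normals, and $Z_{\le a}$ is a function of $U_{\le a}$. In particular, $P_\ell Z$ depends only on the $U_a$ of level at least $\ell$.

\item \textbf{The field $Y$.} A \emph{profile} is a continuous function $\beta\colon[0,d]\to(0,\infty)$. Constants may now depend on $\beta$ as well. Put
\begin{equation}\label{eq:Y}
Y=\sum_a\theta_aU_a\phi_a,\qquad \theta_a^2=2L\,(\pi/L)^d\,\beta(\ell/m)\,w_a\quad\text{for $a$ of level $\ell$}.
\end{equation}
This is a stationary Gaussian field. Lemma~\ref{lem:fourier}(i) applies to it with $a=Cm^{1-d}$. We say that $\beta$ is \emph{subcritical at $\sigma$} if
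\begin{equation}\label{eq:sub}
\int_{0\le u\le b,\ |u|\ge\sigma}\beta(|u|)\,du\le(1-3\kappa)(|b|-\sigma)\qquad\text{for all $b\in[0,1]^d$ with $|b|\ge\sigma$.}
\end{equation}

\item \textbf{Test function.} Partition $[0,1)^d$ into cubes $Q$ of side $1/N$, where the constant $N$ is chosen in Lemma~\ref{lem:two}. Let $Y_Q$ be the part of $Y$ in the blocks with $r/m\in Q$. These fields are independent. By \eqref{eq:riemann} their variances are $V_Q=2L(\int_Q\beta(|u|)\,du+o(1))\ge cm$. Define
\[
\mu^\pm(t)=\prod_Qe^{\pm Y_Q(t)-V_Q/2}\ \mathbf 1\bigl[\pm Y_Q(t)\le(1+\kappa)V_Q\bigr],\qquad\nu=\tfrac12(\mu^+-\mu^-).
\]
\end{itemize}

Tilting the law of $U$ by the exponential in $\mu^+(t)$ turns the indicators into the event $\{Y_Q(t)\le\kappa V_Q\text{ for all }Q\}$. This event fails with probability $O(e^{-cm})$, and the same holds for $\mu^-$. So for any linear function $\zeta$ of $U$,
\begin{equation}\label{eq:one}
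\E\mu^\pm(t)=1-O(e^{-cm}),\qquad\E\,\zeta\nu(t)=\E\,\zeta Y(t)+O\bigl(e^{-cm}(\E\zeta^2)^{1/2}\bigr).
\end{equation}

\subsection{Correlation lemmas}

\begin{lemma}[Privacy bound]\label{lem:privacy}
Suppose that $Z_0$ has finite second moments and that $\KL(Z+v_x\|Z)\le\rho'+o(1)$ uniformly in $x$, for a fixed $\rho'>0$. Then for every profile $\beta$,
\[
\E\ip ZY\ge\Bigl[\Bigl(\int_0^d\beta^{1/3}g\Bigr)^{3/2}-o(1)\Bigr]\frac R{\sqrt{\rho'}} .
\]
\end{lemma}
\begin{proof}
All sums in this proof are over active indices. Let $\chi_a(x)=\ip{v_x}{\phi_a}/w_a$. The map $f\mapsto(\ip{v_x}f)_x$ is a Fourier multiplier of modulus $w_k$. So the $\chi_a$ are orthonormal, and $\chi_a$ has the same frequency as $\phi_a$. Define
\[
q_a=\avg_x\ \chi_a(x)\,\E\,U_a(Z+v_x),\qquad S(x,z)=\sum_aq_a\chi_a(x)U_a(z).
\]
For each $x$, the score $S(x,Z)$ is a centered Gaussian with variance $\sum_aq_a^2\chi_a(x)^2$. Apply the Donsker--Varadhan inequality to $S(x,\cdot)$ and average over $x$. This gives $\sum_aq_a^2\le\rho'+o(1)+\frac12\sum_aq_a^2$, that is,
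\begin{equation}\label{eq:q}
\sum_aq_a^2\le2\rho'+o(1).
\end{equation}

Next we show that the finite shifts in $q_a$ can be replaced by derivatives. Let $a$ have level $\ell$. Then $U_a(Z+v_x)=U_a(Z+P_{\ge\ell}v_x)$. Absorbing this shift into $\Gamma$ gives
\[
\E\,U_a(Z+v_x)=\E\bigl[U_a\,e^{X_\ell(x)-\frac12\Var X_\ell(x)}\bigr],\qquad X_\ell=\sum_{a'\text{ of level}\ge\ell}\frac{w_{a'}}{\sqrt{\sigma_{a'}}}\,\xi_{a'}\chi_{a'} .
\]
The field $X_\ell$ is stationary, with spectrum $w_k/(\kappa^2m^d)$ on the levels at least $\ell$. Write the exponential as $1+X_\ell+f_\ell$. The constant contributes nothing to $q_a$. By Gaussian integration by parts in $\xi_a$, the linear term contributes
\[
q_a^0:=\frac{w_a}{\sqrt{\sigma_a}}\,\E\,U_a\xi_a=w_a\,\E\,\partial_aU_a(Z)>0 .
\]
The remainder is $\E\,U_a\ip{f_\ell}{\chi_a}$. By Cauchy--Schwarz, the sum of $(q_a-q_a^0)^2$ over level $\ell$ is at most $\E\|P_\ell f_\ell\|_2^2$.

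Let $K$ be the covariance function of $X_\ell$. Then $f_\ell$ has covariance function $e^K-1-K$. We have $|K|\le C$, and $|K(t)|\le Cm^{-d}(1+|\Delta_\ell(t)|)^d$ by Lemma~\ref{lem:fourier}(i). Lemma~\ref{lem:fourier}(ii) now gives $\E\|P_\ell f_\ell\|_2^2\le Cm^{-d-1}$. Summing over the levels and using \eqref{eq:q},
\begin{equation}\label{eq:q0}
\sum_a(q_a^0)^2\le2\rho'+o(1).
\end{equation}

Given $U_{<a}$, the variable $Z_a$ is an increasing function of $U_a$ with derivative $1/\partial_aU_a(Z)$. Integration by parts and Jensen's inequality give
\[
\E\,Z_aU_a=\E\frac1{\partial_aU_a(Z)}\ge\frac{w_a}{q_a^0}.
\]
By H\"older's inequality,
\[
\E\ip ZY\ge\sum_a\frac{\theta_aw_a}{q_a^0}\ge\Bigl(\sum_a(\theta_aw_a)^{2/3}\Bigr)^{3/2}\Bigl(\sum_a(q_a^0)^2\Bigr)^{-1/2}.
\]
Finally, \eqref{eq:riemann} gives $\sum_a(\theta_aw_a)^{2/3}=(2L)^{1/3}(L/\pi)^{2d/3}(\int\beta^{1/3}g+o(1))$. Combine this with \eqref{eq:q0}.
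\end{proof}

The accuracy bound rests on the following two-point estimate.

\begin{lemma}[Two-point estimate]\label{lem:two}
There is a choice of $N$, depending only on $d,\kappa,\beta$, such that the following holds for large $m$. Suppose $\beta$ is subcritical at $\ell/m$. Define $\tilde\mu^\pm$ like $\mu^\pm$, after independently resampling the $U_a$ of level below $\ell$. Let $K$ be the covariance function of $P_{\ge\ell}Y$, let $\Delta=\Delta_\ell(t)$, and let $\epsilon,\epsilon'$ be signs. Then
\[
\E\,\mu^\epsilon(0)\tilde\mu^{\epsilon'}(t)\le C\,2^{(1-\kappa/2)\Delta_+}.
\]
If $|\Delta|\le m^{1/(2d)}$, then $|K(t)|=o(1)$ and $\E\,\mu^\epsilon(0)\tilde\mu^{\epsilon'}(t)=e^{\epsilon\epsilon'K(t)}+O(e^{-cm})$.
\end{lemma}
\begin{proof}
The expectation is a product over the cubes $Q$. Let $c_Q=\epsilon\epsilon'\sum K_r(t)$, where the sum is over $r/m\in Q$ with $|r|\ge\ell$. By exponential tilting, the factor belonging to $Q$ is
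\[
T_Q=e^{c_Q}\Pr\bigl[\zeta\le\kappa V_Q-c_Q,\ \zeta'\le\kappa V_Q-c_Q\bigr],
\]
where $\zeta,\zeta'$ are centered jointly Gaussian variables of variance $V_Q$. Thus $T_Q\le e^{c_Q}$. We also have $T_Q\le e^{(1/2+\kappa)V_Q}$, because each truncated exponential is at most this number and has mean at most $1$. Lemma~\ref{lem:fourier}(i) gives
\begin{equation}\label{eq:cQ}
\sum_Q|c_Q|\le C_1m^{1-d}(1+|\Delta|)^d2^{-\Delta_-},
\end{equation}
where $C_1$ does not depend on $N$.

If $|\Delta|\le m^{1/(2d)}$, the right side is $O(m^{3/2-d})=o(1)$. Each probability above is then $1-O(e^{-cm})$, which proves the second claim.

Since $d\ge2$, we can fix $\eta>0$, independent of $N$, such that \eqref{eq:cQ} is at most $(1+\Delta_+)/4$ whenever $\Delta\le\eta m$. In that range $\prod_QT_Q\le2\cdot2^{\Delta_+/2}$.

Now let $\Delta>\eta m$, and put $b=j(t)/m$. Call $Q$ \emph{near} if it contains a point $u$ with $|u|\ge\ell/m$ and $u_i\le b_i+1/N$ for all $i$. If $Q$ is not near, every block counted in $c_Q$ has $r_i-j_i>m/N$ for some $i$. Then $c_Q=o(1)$ by Lemma~\ref{lem:fourier}(i).

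The union of the near cubes lies in $\{u:u_i\le b_i+2/N\text{ for all }i,\ |u|\ge\ell/m-d/N\}$. Inside the unit cube, this set exceeds the region in \eqref{eq:sub} by volume at most $3d/N$. Choose $N$ so that $3d\|\beta\|_\infty/N\le\kappa\eta/4$. Since $L=(m+O(1))\log2$, for large $m$ we get
\[
\sum_{Q\text{ near}}\frac{V_Q}2\le L\Bigl((1-3\kappa)\frac\Delta m+\frac{\kappa\eta}4+o(1)\Bigr)\le\Bigl(1-\frac{5\kappa}2\Bigr)\Delta\log2 .
\]
Use $T_Q\le e^{(1+2\kappa)V_Q/2}$ for near cubes and $T_Q\le e^{c_Q}$ for the others. The claim follows from $(1+2\kappa)(1-5\kappa/2)\le1-\kappa/2$.
\end{proof}

\begin{lemma}[Accuracy bound]\label{lem:accuracy}
Suppose $\E\|Z\|_\infty^2\le CR^2$.
\begin{enumerate}
\item[(i)] If $\beta$ is subcritical at $0$, then $\E\ip Z\nu\le\E\|Z\|_\infty+o(R)$.
\item[(ii)] If $\beta$ is subcritical at every $\sigma\in[0,d]$, then $\E\ip ZY\le\E\|Z\|_\infty+o(R)$.
\end{enumerate}
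\end{lemma}
\begin{proof}
(i) Let $\bar\mu^\pm=\avg_t\mu^\pm(t)$. By stationarity, $\E(\bar\mu^\pm)^2=\avg_t\E\mu^\pm(0)\mu^\pm(t)$. Apply Lemma~\ref{lem:two} with $\ell=0$. Points of depth at most $m^{1/(2d)}$ contribute at most $1+o(1)$. By \eqref{eq:fraction}, the other points contribute at most
\[
Cm^{d-1}\sum_{\Delta>m^{1/(2d)}}2^{-\kappa\Delta/2}=o(1).
\]
With \eqref{eq:one}, this gives $\E(\bar\mu^\pm-1)^2=o(1)$. Now use $\ip Z\nu\le\|Z\|_\infty(\bar\mu^++\bar\mu^-)/2$ and Cauchy--Schwarz.

(ii) Let $\nu_\ell$ be the conditional expectation of $\nu$ given the $U_a$ of level at least $\ell$. Put $f_\ell=\nu_\ell-P_{\ge\ell}Y$, which is a stationary field. Since $P_\ell Z$ depends only on those $U_a$,
\begin{equation}\label{eq:split}
\E\ip Z\nu=\sum_\ell\E\ip{P_\ell Z}{\nu_\ell}=\E\ip ZY+\sum_\ell\E\ip{P_\ell Z}{P_\ell f_\ell}.
\end{equation}
In the notation of Lemma~\ref{lem:two}, $\E\nu_\ell(0)\nu_\ell(t)=\E\nu(0)\tilde\nu(t)$, where $\tilde\nu=(\tilde\mu^+-\tilde\mu^-)/2$. By \eqref{eq:one}, each of the two cross terms between $\nu_\ell$ and $P_{\ge\ell}Y$ equals $K(t)+O(e^{-cm})$. So the covariance function of $f_\ell$ is
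\[
H(t)=\E\nu(0)\tilde\nu(t)-K(t)+O(e^{-cm}).
\]
For $|\Delta|\le m^{1/(2d)}$, Lemmas~\ref{lem:two} and~\ref{lem:fourier}(i) give
\[
|H(t)|\le|\sinh K(t)-K(t)|+O(e^{-cm})\le Cm^{3-3d}(1+|\Delta|)^{3d}.
\]
For all other $\Delta$ we have $|H(t)|\le Cm\,2^{(1-\kappa/2)\Delta_+}$. In Lemma~\ref{lem:fourier}(ii), the contribution of the latter range is smaller than any power of $m$. Hence $\E\|P_\ell f_\ell\|_2^2\le Cm^{2-2d}$, and
\[
\sum_\ell\E\|P_\ell f_\ell\|_2^2\le Cm^{3-2d}=o(1).
\]
Also $\sum_\ell\E\|P_\ell Z\|_2^2=\E\|Z\|_2^2\le CR^2$. By Cauchy--Schwarz the last sum in \eqref{eq:split} is $o(R)$, and (ii) follows from (i).
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}(a)]
Let $M$ be $\rho$-KL-private. Since $J_d^{3/2}<\sqrt d$ (Appendix~\ref{app:gauss}), we may assume that $\err(M)\le\sqrt{d/\rho}\,R$. Take $Z_0$ from Lemma~\ref{lem:additive} and $Z=Z_0+\Gamma$. Choose the profile $\beta=(1-3\kappa)/p$, which is subcritical at every $\sigma$ by Lemma~\ref{lem:box}. Lemmas~\ref{lem:privacy} and~\ref{lem:accuracy}(ii) give
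\[
\sqrt{\frac{1-3\kappa}{e^\kappa\rho}}\Bigl(\int_0^dp^{-1/3}g\Bigr)^{3/2}R-o(R)\ \le\ \E\ip ZY\ \le\ \err(M)+C_d\kappa R+o(R).
\]
The $o(R)$ terms are uniform in $M$. Let $m\to\infty$ and then $\kappa\to0$. By \eqref{eq:J}, $\inf_M\err(M)\ge(J_d^{3/2}-o(1))R/\sqrt\rho$.
\end{proof}

\appendix

\section{The matching mechanism}\label{app:upper}

By Lemma~\ref{lem:periodic} it suffices to answer $\Psi$. We start from Gaussian noise and penalize large values of each of its high-frequency parts. One data point affects these parts only on a small region, where the penalty is typically negligible. This is why the penalty costs almost no privacy.

\subsection{Definition}

Let $\mathcal G$ be the law of the field $Y$ in \eqref{eq:Y} with profile $\beta=1/p$. It is a nondegenerate Gaussian measure on the span $\mathcal E$ of the active frequencies. Put
\[
\lambda=(L/\pi)^d\sqrt{\frac{J^{(\kappa)}}{4L\rho}},\qquad\lambda_\ell=\lambda\,p(\ell/m)^{2/3},\qquad T=\sum_\ell\lambda_\ell P_\ell,\qquad u_x=T^{-1}v_x .
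\]
The mechanism outputs $\Psi D+Ty$, where $y\in\mathcal E$ is drawn from a law $\mathcal P$ defined below. Adding the point $x$ amounts to shifting $y$ by $u_x$. By \eqref{eq:riemann} and \eqref{eq:J}, the squared Cameron--Martin norm of this shift is
\begin{equation}\label{eq:sens}
\|u_x\|_{\mathcal G}^2=\frac{(L/\pi)^{2d}}{2L\lambda^2}\Bigl(\int_0^dp^{-1/3}g+o(1)\Bigr)\le2\rho+o(1).
\end{equation}

Define thresholds and penalties by
\[
\tau_\ell=2L(d-\ell/m)+\kappa L,\qquad\Pi_{\ell,t}(y)=e^{-\tau_\ell}\cosh\bigl((P_{\ge\ell}y)(t)\bigr),\qquad\Lambda_0=\sum_{\ell,t}\Pi_{\ell,t}.
\]
By \eqref{eq:riemann} and Lemma~\ref{lem:box} with $b=(1,\dots,1)$, the variance of $(P_{\ge\ell}Y)(t)$ is at most $2L(d-\ell/m)+o(L)$, uniformly in $\ell$. Hence
\begin{equation}\label{eq:Pi}
\E_{\mathcal G}\Pi_{\ell,t}\le n^{-(d-\ell/m)-\kappa+o(1)}.
\end{equation}

We next isolate the part of the penalty that one data point can affect. Let $\psi_r$ be the part of the series \eqref{eq:psi} with $2^r\le k<2^{r+1}$, and let $\delta(t)$ be the distance from $(t+\frac12)/n$ to the nearest integer. The bound $|\sin z|\le|z|$ and Abel summation give
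\[
|\psi_r(t)|\le C\min\{2^r\delta(t),\ (2^r\delta(t))^{-1}\}.
\]
Thus $\sum_r|\psi_r(t)|\le C$ and $\avg_t|\psi_r(t)|\le Cm2^{-r}$. Fix a constant $C_2\ge1$ that bounds $\sum_r\prod_i|\psi_{r_i}(t_i)|$, and set
\[
\omega_\ell(t)=\max\Bigl\{\mathbf 1[t=0],\ \frac1{C_2}\sum_{|r|\ge\ell}\prod_i|\psi_{r_i}(t_i)|\Bigr\},\qquad\Lambda_x=\sum_{\ell,t}\omega_\ell(t-x)\,\Pi_{\ell,t}.
\]
Then $0\le\omega_\ell\le1$ and $\sum_t\omega_\ell(t)\le1+Cn^dm^{2d}2^{-\ell}$. Also $|(P_{\ge\ell}u_x)(t)|\le C\omega_\ell(t-x)/\lambda$. Using \eqref{eq:Pi} and $|\sinh|\le\cosh$, for large $m$ we get
\begin{equation}\label{eq:local}
\E_{\mathcal G}\Lambda_x\le1,\qquad|\partial_{u_x}\Lambda_0|\le C\Lambda_x/\lambda,\qquad\Pi_{\ell,x}\le\Lambda_x .
\end{equation}

Let $\Phi=\max_x\log\Lambda_x$. Each $\Lambda_x$ is a positive combination of exponentials of linear functions, so $\Phi$ is convex. It is also even. Put
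\[
s_0=\log((d+2)L),\qquad\mathcal S=\{\Phi\le s_0+1\},\qquad\Lambda(y)=\sup_{y'\in\mathcal S}\bigl(\Lambda_0(y')+\partial_{y-y'}\Lambda_0(y')\bigr).
\]
The set $\mathcal S$ contains $0$, because $\Lambda_x(0)\le\E_{\mathcal G}\Lambda_x\le1$. The function $\Lambda$ is a supremum of tangent planes of $\Lambda_0$. It is even and convex, satisfies $0\le\Lambda\le\Lambda_0$, and equals $\Lambda_0$ on $\mathcal S$. We let $\mathcal P$ be the probability measure proportional to $e^{-\Lambda}\mathcal G$.

\subsection{Privacy and error}

\begin{lemma}[Privacy]\label{lem:mech-private}
The mechanism is $(\rho+o(1))$-zCDP.
\end{lemma}
\begin{proof}
By \eqref{eq:local}, every tangent plane in the definition of $\Lambda$ has slope at most $\eta=CL/\lambda=O(L^{3/2-d})=o(1)$ along every $u_x$. Hence $|\Lambda(y+su)-\Lambda(y)|\le\eta|s|$ for $u=\pm u_x$ and all $y,s$. For $\alpha>1$ this gives
\[
-\alpha\Lambda(y-u)+(\alpha-1)\Lambda(y)\le-\Lambda(y-\alpha u)+2(\alpha-1)\eta .
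\]
The density $G$ of $\mathcal G$ satisfies $G(y-u)^\alpha G(y)^{1-\alpha}=G(y-\alpha u)\,e^{\alpha(\alpha-1)\|u\|_{\mathcal G}^2/2}$. Multiply this by the exponential of the previous inequality and integrate. The R\'enyi divergence of order $\alpha$ of the shifted law from $\mathcal P$ is then at most $\alpha\|u\|_{\mathcal G}^2/2+2\eta$. Now apply \eqref{eq:sens}.
\end{proof}

\begin{lemma}[The penalty is effective]\label{lem:effective}
$\mathcal P(\Phi\le s_0)=1-o(1)$.
\end{lemma}
\begin{proof}
Let $\mathcal P_0$ be the probability measure proportional to $e^{-\Lambda_0}\mathcal G$. Both $\Lambda_x$ and $\Lambda_0-\Lambda_x$ are even and convex. Gaussian correlation, Jensen's inequality and \eqref{eq:local} give
\[
\E_{\mathcal P_0}e^{\Lambda_x}=\frac{\E_{\mathcal G}e^{-(\Lambda_0-\Lambda_x)}}{\E_{\mathcal G}e^{-\Lambda_0}}\le\frac1{\E_{\mathcal G}e^{-\Lambda_x}}\le e .
\]
By Markov's inequality and a union bound, $\mathcal P_0(\Phi>s_0)\le e\,n^{-2}\le1/n$.

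Let $W(s)=\mathcal P(\Phi\le s)$. The measures $\mathcal P$ and $\mathcal P_0$ are proportional on $\mathcal S$, so $W(s_0+1)\le(1-1/n)^{-1}W(s_0)$. By Pr\'ekopa's theorem $W$ is log-concave. Therefore
\[
W(s)\le(1-1/n)^{-(s-s_0)}\,W(s_0)\qquad(s\ge s_0+1).
\]
On the other hand, Gaussian correlation and \eqref{eq:local} give $W(s)\ge\mathcal G(\Phi\le s)\ge1-n^de^{-s}$. Taking $s=(d+1)L$ yields $W(s_0)\ge(1-1/n)^{1+(d+1)L}=1-o(1)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(a)]
On $\{\Phi\le s_0\}$, the last inequality in \eqref{eq:local} gives $\|P_{\ge\ell}y\|_\infty\le\tau_\ell+O(\log L)$ for every $\ell$. With $\lambda_{-1}=0$ we have $T=\sum_\ell(\lambda_\ell-\lambda_{\ell-1})P_{\ge\ell}$. The coefficients are nonnegative because $p$ is nondecreasing, and their sum is at most $\lambda$. Summation by parts gives
\[
\|Ty\|_\infty\le\frac{2L}m\sum_{\ell<dm}\lambda_\ell+\lambda(\kappa L+O(\log L))\le2L\lambda\bigl(J^{(\kappa)}+\kappa+o(1)\bigr).
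\]
By Gaussian correlation, $\E_{\mathcal P}\|Ty\|_\infty^2\le\E_{\mathcal G}\|Ty\|_\infty^2\le CR^2$. By Lemma~\ref{lem:effective} and Cauchy--Schwarz, the event $\{\Phi>s_0\}$ adds only $o(R)$ to the expected error. Since $2L\lambda=R\sqrt{J^{(\kappa)}/\rho}$, the error is at most
\[
\sqrt{J^{(\kappa)}}\,\bigl(J^{(\kappa)}+\kappa+o(1)\bigr)R/\sqrt\rho .
\]
Run the construction with $(1-\kappa)\rho$ in place of $\rho$. By Lemmas~\ref{lem:periodic} and~\ref{lem:mech-private}, this gives a $\rho$-zCDP mechanism for $A$ when $m$ is large. Let $m\to\infty$ and then $\kappa\to0$.
\end{proof}

\section{Gaussian noise}\label{app:gauss}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The upper bound is \eqref{eq:gauss}. For the lower bound, let $M$ add Gaussian noise and suppose $\err(M)\le\sqrt{d/\rho}\,R$. Centering the noise preserves privacy and does not increase the error. Lemma~\ref{lem:periodic} then gives centered Gaussian noise $Z_0$ for $\Psi$, with $\E\|Z_0\|_\infty\le\err(M)+o(R)$ and $\KL(Z_0+v_x\|Z_0)\le\rho+o(1)$. Moments of norms of Gaussian vectors are comparable, so $\E\|Z_0\|_\infty^2\le CR^2$.

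Form $Z$ and $U$ as in Section~\ref{sec:setup}. Now $Z$ is a linear function of $U$, so \eqref{eq:one} gives $\E\ip Z\nu=\E\ip ZY+o(R)$ directly. The constant profile $\beta=(1-3\kappa)d$ is subcritical at $0$, because $\prod_ib_i\le(\prod_ib_i)^{1/d}\le|b|/d$. Lemmas~\ref{lem:privacy} and~\ref{lem:accuracy}(i) give
\[
\sqrt{(1-3\kappa)d/\rho}\;R\le\err(M)+C_d\kappa R+o(R).
\]
Let $m\to\infty$ and then $\kappa\to0$.

It remains to compare the constants. Let $\beta_*(s)=1/g(\min\{s,s_*\})$. By \eqref{eq:sstar}, $\int\beta_*g=d$ and $\int\beta_*^{1/3}g=J_d$. Since $\beta_*$ is not constant, Jensen's inequality is strict and gives $J_d^3<d$.
\end{proof}

Finally we justify the last row of the table. We have $g(s_*)=\max_\tau F(\tau)/\tau$, and the maximum is attained at $d-s_*>d/2$. The law of large numbers then gives $g(s_*)\sim2/d$ as $d\to\infty$. Hence $\int_{s_*}^dg=(d-s_*)g(s_*)\to1$, and the part of $J_d$ above $s_*$ is asymptotic to $(d/2)^{1/3}$. By H\"older's inequality, the part below $s_*$ is at most $d^{1/3}F(s_*)^{2/3}=o(d^{1/3})$. So $J_d^{3/2}\sim\sqrt{d/2}$.

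\end{document}
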